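\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\crs}{\operatorname{cr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{A combinatorial characterization of all crossing-minimal drawings of $K_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hill's conjecture on the crossing number of the complete graph was proved in 2026. We determine all drawings that attain the minimum. Measure the angle between two edges at a vertex by the number of steps between them in the rotation. We prove that a simple drawing of $K_n$ is crossing-minimal if and only if every triangle has a side on which all three angles are at most $(n-1)/2$. Equivalently, the rotation system comes from a uniform oriented matroid of rank~$3$ whose dual is neighborly. For even $n$, this gives a bijection between the crossing-minimal drawings of $K_n$, up to weak isomorphism, and the uniform neighborly oriented matroids of rank $n-3$ on $n$ elements. It follows that every crossing-minimal drawing of $K_n$ is convex, which answers a question of Arroyo, McQuillan, Richter and Salazar, and even pseudospherical, as suggested by Arroyo, Richter and Sunohara. We also confirm a conjecture of Bergold {\it et al.}\ on plane subdrawings, and we describe the drawings that can occur inside a crossing-minimal one.
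\end{abstract}

%=====================================================================
\section{Introduction}

We consider drawings of graphs on the oriented sphere, with vertices drawn as distinct points and edges as simple arcs that avoid all vertices except their ends. Two edges may share only finitely many interior points, each of them a proper {\em crossing\/} that lies on no third edge. We write $\crs(D)$ for the number of crossings of a drawing $D$. A drawing is {\em crossing-minimal\/} if no drawing of the same graph has fewer crossings. It is {\em simple\/} if any two edges have at most one common point, counting common endpoints. A standard redrawing argument shows that crossing-minimal drawings are simple.

Hill found drawings of the complete graph $K_n$ with
\[
Z(n)=\frac14\left\lfloor\frac n2\right\rfloor\left\lfloor\frac{n-1}2\right\rfloor\left\lfloor\frac{n-2}2\right\rfloor\left\lfloor\frac{n-3}2\right\rfloor
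\]
crossings and conjectured that they are crossing-minimal~\cite{Guy60,HH63}. The lower bound was first obtained for special classes, among them $2$-page drawings by \'Abrego {\it et al.}~\cite{2page}, monotone and shellable drawings by Balko, Fulek and Kyn\v{c}l~\cite{BFK} and by \'Abrego {\it et al.}~\cite{shellable}, and {\em spherical\/} drawings, whose edges are shortest geodesic arcs, by Streltsova and Wagner~\cite{SW}. In 2026, OpenAI~\cite{OpenAI} proved the full conjecture by the polynomial method. Expositions and extensions were given by Balko~\cite{Balko} and Salazar~\cite{Salazar}.

This settles the value of the minimum, but not which drawings attain it. There are many of them. Bla\v{z}ek and Koman~\cite{BK} found $2$-page examples, which were classified in~\cite{2page}. Balko, Fulek and Kyn\v{c}l~\cite{BFK} listed the monotone examples for $n\le10$ by computer and found some that are not $2$-page drawings. Wagner~\cite{Wagner} observed that Gale duals of neighborly polytopes with $n$ vertices in $\RR^{n-4}$ give spherical drawings with $Z(n)$ crossings, and Mohar~\cite{Mohar} gave a construction from antipodal pairs of points. Kyn\v{c}l~\cite{KMO}, who asked in 2013 what other drawings have $Z(n)$ crossings, recently noted that a construction of Kortenkamp~\cite{Kortenkamp}, applied to oriented matroids, produces $2^{\Omega(n^2)}$ of them.

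Much less was known about the properties that every crossing-minimal drawing must have. In a simple drawing of $K_n$, each triangle $T$ bounds two closed discs, its {\em sides}. A side is {\em convex\/} if it contains the edge between any two vertices that it contains. The drawing is {\em convex\/} if every triangle has a convex side. It is {\em h-convex\/} if convex sides $\Delta_T$ can be chosen so that $T'\subseteq\Delta_T$ implies $\Delta_{T'}\subseteq\Delta_T$. These notions are due to Arroyo, McQuillan, Richter and Salazar~\cite{AMRS}, who asked whether every crossing-minimal drawing of $K_n$ is convex. They proved a partial result and reported Aichholzer's computer verification for $n\le12$. Arroyo, Richter and Sunohara~\cite{ARS} showed that the h-convex drawings are exactly the {\em pseudospherical\/} ones, whose edges extend to closed curves that intersect as great circles do. They suggested that all crossing-minimal drawings might belong to this smaller class.

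We answer these questions by giving a necessary and sufficient condition. The {\em rotation\/} at a vertex is the counter-clockwise cyclic order of its edges, and the {\em rotation system\/} is the collection of all rotations. For distinct vertices $a,b,c$, let the {\em angle\/} $\angle_a(b,c)\in\{1,\dots,n-2\}$ be the number of counter-clockwise steps from $ab$ to $ac$ in the rotation at $a$. A full turn has $n-1$ steps. When a triangle is traversed in the order $a,b,c$, the angles of its left side are
\[
\angle_a(b,c),\qquad \angle_b(c,a),\qquad \angle_c(a,b),
\]
and the angles of its right side are their complements to $n-1$. We call a side {\em small\/} if its three angles are all at most $(n-1)/2$.

A {\em chirotope\/} on a set $V$ is, in this paper, an alternating map $\chi$ from the ordered triples of distinct elements of $V$ to $\{+,-\}$ with the following property: for every $a\in V$ there are vectors $u_b\in\RR^2$, $b\in V\setminus\{a\}$, such that $\chi(a,b,c)=\sgn\det(u_b,u_c)$. This is a restatement of the three-term Grassmann--Pl\"ucker relations, so the pairs $\{\chi,-\chi\}$ are exactly the uniform oriented matroids of rank~$3$; see~\cite[Sections 3.5 and 3.6]{OM}. The counter-clockwise cyclic order of the vectors $u_b$ depends only on $\chi$ and $a$, and these orders form the {\em rotation system of $\chi$}. The chirotope is {\em balanced\/} if, for all $a\ne b$, the numbers of elements $c$ with $\chi(a,b,c)=+$ and with $\chi(a,b,c)=-$ differ by at most one. Balanced chirotopes on $n$ elements are the duals of the uniform neighborly oriented matroids of rank $n-3$~\cite{Padrol,Sturmfels}.

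\begin{theorem}\label{thm_main}
Let $D$ be a simple drawing of $K_n$, $n\ge5$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $D$ is crossing-minimal, that is, $\crs(D)=Z(n)$.
\item Every triangle of $D$ has a small side.
\item The rotation system of $D$ is the rotation system of a balanced chirotope.
\end{enumerate}
\end{theorem}

Two simple drawings of $K_n$ on the same vertex set are {\em weakly isomorphic\/} if the same pairs of edges cross in both. The next theorem turns Theorem~\ref{thm_main} into a classification.

\begin{theorem}\label{thm_bijection}
Let $|V|=n\ge5$. The rotation system of every balanced chirotope on $V$ is realized by a crossing-minimal drawing of $K_n$. For even $n$, this induces a bijection between the uniform neighborly oriented matroids of rank $n-3$ on $V$ and the weak isomorphism classes of crossing-minimal drawings of $K_n$ with vertex set $V$.
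\end{theorem}

For example, the three crossing-minimal drawings of $K_8$ correspond to the three neighborly $4$-polytopes with eight vertices. For odd $n$, several chirotopes can give the same drawing, and Lemma~\ref{lem_sides} says exactly which.

\begin{corollary}\label{cor_convex}
Every crossing-minimal drawing of $K_n$, $n\ge 5$, is h-convex. Hence it is convex and pseudospherical.
\end{corollary}

Our main contribution is the implication (i)$\Rightarrow$(ii), which is proved in Section~\ref{sec_angles}. We start from the argument of~\cite{OpenAI}, which can be read as placing an isotropic subspace of dimension $Z(n)$ in a symplectic space of dimension $2\crs(D)$. We show that every way of halving the rotation at a vertex gives a vector orthogonal to this subspace. When $\crs(D)=Z(n)$, these vectors must also be orthogonal to each other, and we extract the condition on angles from the poles of the resulting identities.

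In Section~\ref{sec_description} we pass from angles to chirotopes and finish the proofs of both theorems. The implication (iii)$\Rightarrow$(i) is the oriented matroid form of Wagner's observation, and we include a short proof. Section~\ref{sec_convex} contains Corollary~\ref{cor_convex} and two further consequences. Open problems are collected in the last section.

%=====================================================================
\section{Angles in crossing-minimal drawings}\label{sec_angles}

Throughout this section, $D$ is a simple drawing of $K_n$ with vertex set $V$, and $n\ge5$. Put
\[
p=\left\lfloor\frac{n-1}2\right\rfloor,\qquad q=\left\lceil\frac{n-1}2\right\rceil,
\qquad\text{so that}\qquad p+q=n-1,\qquad Z(n)=\binom p2\binom q2 .
\]
Let $X$ be the set of ordered pairs $(e,e')$ of crossing edges; thus $|X|=2\crs(D)$. Once $e$ and $e'$ are oriented, set $I(e,e')=1$ if $e'$ crosses $e$ from right to left, and $I(e,e')=-1$ if it crosses from left to right. For edges that do not cross, set $I(e,e')=0$. Exchanging the two edges, or reversing one of them, changes the sign of $I$. In all sums over $X$ below, the summands do not depend on how the edges are oriented.

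A {\em circulation\/} is a real function $\varphi$ on oriented edges such that $\varphi(uv)=-\varphi(vu)$ and $\sum_{v\ne u}\varphi(uv)=0$ for every $u$. The following identity expresses the fact that two closed curves on the sphere have algebraic intersection number zero. Its right-hand side accounts for the intersections at common vertices. The approach goes back to Tutte~\cite{Tutte}; a detailed proof of the identity is in~\cite[Section 2.2]{Balko}.

\begin{lemma}[\cite{Balko,OpenAI}]\label{lem_intersection}
For each $a\in V$, let $\prec_a$ be a linear order on $V\setminus\{a\}$ obtained by cutting the rotation at $a$ at an arbitrary place. Then all circulations $\varphi,\psi$ satisfy
\[
\sum_{(e,e')\in X}I(e,e')\varphi(e)\psi(e')
=\frac12\sum_{a\in V}\ \sum_{c\,\prec_a b}\bigl(\varphi(ab)\psi(ac)-\varphi(ac)\psi(ab)\bigr).
\]
\end{lemma}

\subsection{The symplectic space of a drawing}

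The ideas in this subsection are those of~\cite{OpenAI}: the space of polynomials, the weights, the isolation of a single vertex and the division by $R$. We need a version for both parities of $n$, together with the explicit formula of Lemma~\ref{lem_vertex}, so we give complete proofs.

Choose distinct real numbers $t_v$, $v\in V$. Let $S_d$ be the space of symmetric polynomials in two variables that have degree at most $d$ in each variable. Its dimension is $\binom{d+2}{2}$. For $g\in S_d$ and an edge $e=uv$, we write $g(e)=g(t_u,t_v)$. In the same way, an element of $S_d\otimes S_{d'}$ is a polynomial $G(\xi,\eta;\xi',\eta')$ that can be evaluated at an ordered pair of edges. We use the polynomials
\[
f_A=\prod_{r\in A}(\xi-t_r)(\eta-t_r)\in S_{|A|},\qquad
R=(\xi-\xi')(\xi-\eta')(\eta-\xi')(\eta-\eta')\in S_2\otimes S_2,
\]
where $A\subseteq V$. The value $f_A(e)$ is zero exactly when $e$ has an endpoint in $A$. The value $R(e,e')=R(e',e)$ is zero exactly when $e$ and $e'$ have a common endpoint. In particular, $R$ has no zero on $X$.

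Define
\[
w_v=\prod_{r\in V\setminus\{v\}}\frac1{t_v-t_r},\qquad \omega(uv)=w_uw_v(t_u-t_v).
\]
By Lagrange interpolation, $\sum_vw_vh(t_v)=0$ for every polynomial $h$ of degree at most $n-2$. Hence $e\mapsto\omega(e)g(e)$ is a circulation for every $g\in S_{n-3}$. For $G\in S_{n-3}\otimes S_{n-3}$, put $G_a(b,c)=\omega(ab)\omega(ac)G(ab,ac)$. Writing $G$ as a sum of products and using Lemma~\ref{lem_intersection}, we get
\begin{gather}
\sum_{b,c\in V\setminus\{a\}}G_a(b,c)=0\quad\text{for every }a\in V,\label{eq_zero}\\
\sum_{(e,e')\in X}I(e,e')\omega(e)\omega(e')G(e,e')
=\frac12\sum_{a\in V}\ \sum_{c\,\prec_a b}\bigl(G_a(b,c)-G_a(c,b)\bigr).\label{eq_identity}
\end{gather}

On the space $\RR^X$ of real functions on $X$, consider the bilinear form
\[
\Omega(y,y')=\sum_{(e,e')\in X}I(e,e')\omega(e)\omega(e')R(e,e')\;y(e,e')\,y'(e',e).
\]
The coefficients are nonzero and change sign when $e$ and $e'$ are exchanged. Thus $\Omega$ is skew-symmetric and nondegenerate. Let $\mathcal P=S_{p-2}\otimes S_{q-2}$, a space of dimension $Z(n)$. Each $P\in\mathcal P$ defines a function on $X$, which we also denote by $P$. Let $L\subseteq\RR^X$ be the space of these functions.

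A {\em split at\/} a vertex $a$ is an ordered partition $(B,C)$ of $V\setminus\{a\}$ with $|B|=p$ and $|C|=q$. To a split we assign the vector $y_{B,C}\in\RR^X$ given by
\[
y_{B,C}(e,e')=\frac{f_B(e)f_C(e')}{R(e,e')}.
\]

\begin{lemma}\label{lem_vertex}
Let $(B,C)$ be a split at $a$, and let $\prec$ be obtained by cutting the rotation at $a$. There are nonzero numbers $\gamma(b,c)$ such that every $P\in\mathcal P$ satisfies
\[
\Omega(P,y_{B,C})=\sum_{b\in B,\ c\in C,\ c\prec b}\gamma(b,c)\,P(ab,ac).
\]
\end{lemma}

\begin{proof}
Let $G(e,e')=f_C(e)f_B(e')P(e,e')$. Since $p+q-2=n-3$, we have $G\in S_{n-3}\otimes S_{n-3}$, and the left-hand side of~\eqref{eq_identity} equals $\Omega(P,y_{B,C})$. Every vertex $v\ne a$ lies in $B$ or in $C$, so $G_v=0$. Further, $G_a(b,c)=0$ unless $b\in B$ and $c\in C$; in particular, $G_a(b,b)=0$. By~\eqref{eq_zero}, the right-hand side of~\eqref{eq_identity} is therefore $\sum_{c\prec b}G_a(b,c)$. The lemma follows with $\gamma(b,c)=\omega(ab)\omega(ac)f_C(ab)f_B(ac)$.
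\end{proof}

\begin{lemma}\label{lem_isotropic}
The form $\Omega$ vanishes on $L\times L$, and $\dim L=Z(n)$.
\end{lemma}

\begin{proof}
For $P,P'\in\mathcal P$, the polynomial $G(e,e')=R(e,e')P(e,e')P'(e',e)$ belongs to $S_{n-3}\otimes S_{n-3}$ and vanishes on all pairs of edges with a common endpoint. So~\eqref{eq_identity} gives $\Omega(P,P')=0$.

Suppose that a nonzero $P\in\mathcal P$ vanishes on $X$, and take one of smallest total degree. Fix a vertex $a$. We prove that $P(ab,ac)=0$ for all distinct $b,c\in V\setminus\{a\}$, by induction on $\angle_a(c,b)$.

Call one of the other $n-3$ vertices {\em inner\/} if it is met on the way from $c$ to $b$ in the rotation at $a$, and {\em outer\/} otherwise. List the outer vertices in counter-clockwise order, starting after $b$, and then list the inner ones. Let $C$ consist of $c$ and the first $q-1$ vertices of the list, and let $B$ consist of $b$ and the remaining $p-1$ vertices. We can cut the rotation so that the linear order is
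\[
\text{outer vertices of }B,\quad c,\quad\text{inner vertices},\quad b,\quad\text{outer vertices of }C.
\]
If $c'\in C$ precedes $b'\in B$, then both lie in the interval from $c$ to $b$. Hence either $(b',c')=(b,c)$ or $\angle_a(c',b')<\angle_a(c,b)$. By Lemma~\ref{lem_vertex} and the induction hypothesis, $0=\Omega(P,y_{B,C})=\gamma(b,c)P(ab,ac)$. This completes the induction.

The degree of $P$ in each variable is less than $n-2$, so $P(t_a,\eta;t_a,\eta')$ is the zero polynomial for every $a$. The degree of $P(\xi,\eta;\xi,\eta')$ in $\xi$ is at most $n-5$, so this is the zero polynomial too. Thus $\xi-\xi'$ divides $P$, and by the symmetries of $P$ so do the other three factors of $R$. Now $P/R$ is a nonzero element of $\mathcal P$ of smaller degree that vanishes on $X$, a contradiction.
\end{proof}

Let $L^\perp$ be the orthogonal complement of $L$ with respect to $\Omega$. By Lemma~\ref{lem_isotropic},
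\begin{equation}\label{eq_dim}
L\subseteq L^\perp\qquad\text{and}\qquad \dim L^\perp-\dim L=2\bigl(\crs(D)-Z(n)\bigr).
\end{equation}
The nonnegativity of this number is the theorem of~\cite{OpenAI}.

\subsection{Halvings at two vertices}

A split $(B,C)$ at $a$ is a {\em halving\/} if $B$ and $C$ are intervals of the rotation at $a$. The next lemma is the only place where we use that the drawing is crossing-minimal.

\begin{lemma}\label{lem_halvings}
Suppose that $\crs(D)=Z(n)$. Let $a\ne b$, let $(B,C)$ be a halving at $a$, and let $(B',C')$ be a halving at $b$. Put
\[
U=V\setminus(B\cup C'),\qquad W=V\setminus(C\cup B').
\]
\begin{enumerate}[\rm(a)]
\item If $b\in U$ and $a\in W$, then no edge $bu$ with $u\in U$ crosses an edge $av$ with $v\in W$.
\item If $a,b,x$ are distinct vertices of $U$, then all vertices of $W$ lie on the same side of the triangle $abx$.
\end{enumerate}
\end{lemma}

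\begin{proof}
Cut the rotation at $a$ so that all of $B$ precedes all of $C$. The sum in Lemma~\ref{lem_vertex} is then empty, so $y_{B,C}\in L^\perp$. In the same way, $y_{B',C'}\in L^\perp$. By~\eqref{eq_dim} we have $L^\perp=L$, and therefore
\begin{equation}\label{eq_orth}
\Omega(y_{B,C},y_{B',C'})=0.
\end{equation}

We write this equation out. The summand of a pair $(e,e')$ contains the product $f_B(e)f_{C'}(e)f_C(e')f_{B'}(e')$, so it is zero unless $e\subseteq U$ and $e'\subseteq W$. The sets $U$ and $W$ are disjoint, since $B\cup C\cup B'\cup C'=V$. Moreover, $B\cap C'=W\setminus\{a,b\}$ and $C\cap B'=U\setminus\{a,b\}$. For $u\in U$ and $u'\in W$, put
\begin{equation}\label{eq_lambda}
\lambda_u=\frac{\prod_{r\in W\setminus\{a,b\}}(t_u-t_r)}{\prod_{r\in U\setminus\{u\}}(t_u-t_r)},\qquad
\mu_{u'}=\frac{\prod_{r\in U\setminus\{a,b\}}(t_{u'}-t_r)}{\prod_{r\in W\setminus\{u'\}}(t_{u'}-t_r)}.
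\end{equation}
Then $\lambda_u=w_u\prod_{r\in B}(t_u-t_r)\prod_{r\in C'}(t_u-t_r)$, and the analogous formula with $C$ and $B'$ holds for $\mu_{u'}$. Hence~\eqref{eq_orth} becomes
\begin{equation}\label{eq_rational}
\sum_{\substack{(uv,\,u'v')\in X\\ u,v\in U,\ u',v'\in W}}
I(uv,u'v')\,\frac{(t_u-t_v)(t_{u'}-t_{v'})}{R(uv,u'v')}\,\lambda_u\lambda_v\,\mu_{u'}\mu_{v'}=0.
\end{equation}
This holds for {\em every\/} choice of distinct numbers $t_v$. We will isolate a few terms by letting some of these numbers collide.

Suppose that $U_0\subseteq U$ and $W_0\subseteq W$ satisfy
\begin{equation}\label{eq_sizes}
a,b\in U_0\cup W_0,\qquad |W_0\setminus\{a,b\}|=|U_0|-1,\qquad |U_0\setminus\{a,b\}|=|W_0|-1.
\end{equation}
Fix distinct nonzero numbers $s_v$, $v\in V$. For small $\varepsilon>0$, let $t_v=\varepsilon s_v$ if $v\in U_0\cup W_0$, and let $t_v=s_v$ otherwise. Define $\lambda^0_u$ and $\mu^0_{u'}$ by~\eqref{eq_lambda} with $U_0,W_0,s$ in place of $U,W,t$.

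Let $\varepsilon\to0$. For $u\in U\setminus U_0$, the number $\lambda_u$ stays bounded. For $u\in U_0$, its numerator and denominator contain the same power of $\varepsilon$, by~\eqref{eq_sizes}, and so
\[
\lambda_u\longrightarrow\lambda_u^0\cdot\frac{\prod_{r\in W\setminus W_0}(-s_r)}{\prod_{r\in U\setminus U_0}(-s_r)}.
\]
The last fraction is nonzero and independent of $u$. The same statements hold for $\mu$. Consider a term of~\eqref{eq_rational} in which $i$ of the vertices $u,v$ lie in $U_0$ and $j$ of the vertices $u',v'$ lie in $W_0$. The fraction displayed in that term has order
\[
\varepsilon^{\binom i2+\binom j2-ij}.
\]
The exponent is $-2$ for $i=j=2$, and at least $-1$ in all other cases. Multiplying~\eqref{eq_rational} by $\varepsilon^2$ and passing to the limit, we obtain
\begin{equation}\label{eq_local}
\sum_{\substack{(uv,\,u'v')\in X\\ u,v\in U_0,\ u',v'\in W_0}}
I(uv,u'v')\,\frac{(s_u-s_v)(s_{u'}-s_{v'})}{R(s_u,s_v;s_{u'},s_{v'})}\,\lambda^0_u\lambda^0_v\,\mu^0_{u'}\mu^0_{v'}=0.
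\end{equation}

For part (a), take $U_0=\{b,u\}$ and $W_0=\{a,v\}$, which satisfy~\eqref{eq_sizes}. If $bu$ crossed $av$, the sum in~\eqref{eq_local} would consist of a single nonzero term.

For part (b), let $z,z'$ be distinct vertices of $W$. Take $U_0=\{a,b,x\}$ and $W_0=\{z,z'\}$, which again satisfy~\eqref{eq_sizes}. If $(u,v,r)$ is a cyclic shift of $(a,b,x)$, then
\[
\frac{(s_u-s_v)\lambda^0_u\lambda^0_v}{R(s_u,s_v;s_z,s_{z'})}=\frac1{(s_u-s_v)(s_v-s_r)(s_r-s_u)},
\]
and this number is the same for all three shifts. After cancelling a common nonzero factor, \eqref{eq_local} reads
\[
I(ab,zz')+I(bx,zz')+I(xa,zz')=0.
\]
Thus $zz'$ crosses the triangle $abx$ an even number of times, and its ends lie on the same side.
\end{proof}

\subsection{Every triangle has a small side}

\begin{theorem}\label{thm_small}
If $\crs(D)=Z(n)$, then every triangle of $D$ has a small side.
\end{theorem}

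\begin{proof}
Suppose that some triangle has no small side. Then each of its sides has one angle larger than $(n-1)/2$ and another angle smaller than $(n-1)/2$. Choose a side, let $a$ and $b$ be the vertices of two such angles, in this order, and let $x$ be the third vertex. After reflecting the drawing if necessary, we may assume that the chosen side is the left side of the triangle traversed as $a,b,x$.

For $v\in V\setminus\{a,b\}$, put
\[
\alpha(v)=\angle_a(b,v),\qquad \beta(v)=\angle_b(v,a).
\]
Both maps are bijections onto $\{1,\dots,n-2\}$, and $\beta(x)<(n-1)/2<\alpha(x)$. In particular,
\[
\beta(x)<q\le\alpha(x)\qquad\text{and}\qquad\beta(x)\le p<\alpha(x).
\]
We write $\{\alpha<q\}$ for the set of all $v\in V\setminus\{a,b\}$ with $\alpha(v)<q$, and similarly for other inequalities. The sets $\{\alpha<q\}$ and $\{\beta<q\}$ have the same size, and $x$ belongs only to the second. The same is true of $\{\alpha\le p\}$ and $\{\beta\le p\}$. Hence there are vertices $z$ and $z'$ with
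\begin{equation}\label{eq_zz}
\alpha(z)<q\le\beta(z),\qquad \alpha(z')\le p<\beta(z').
\end{equation}

We first show that $z$ lies on the right side of $abx$. Consider the halvings
\[
B=\{\alpha\ge q\},\quad C=\{\alpha<q\}\cup\{b\},\qquad
B'=\{\beta\ge q\},\quad C'=\{\beta<q\}\cup\{a\}.
\]
Here $b,z\in U$ and $a,x\in W$. By Lemma~\ref{lem_halvings}(a), the edge $bz$ does not cross $ax$. It is adjacent to the other two edges of the triangle, so it does not cross them either. Since $\beta(z)>\beta(x)$, it leaves $b$ on the right side, and it stays there.

Next we show that $z'$ lies on the left side. Consider the halvings
\[
B=\{\alpha\le p\},\quad C=\{\alpha>p\}\cup\{b\},\qquad
B'=\{\beta\le p\},\quad C'=\{\beta>p\}\cup\{a\}.
\]
Now $b,x\in U$ and $a,z'\in W$, so $az'$ does not cross $bx$ by Lemma~\ref{lem_halvings}(a). Since $\alpha(z')<\alpha(x)$, the edge $az'$ leaves $a$ on the left side, and it stays there.

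If $n$ is even, then $q=p+1$ and the two conditions in~\eqref{eq_zz} coincide. We may then take $z'=z$, a contradiction. If $n$ is odd, then $q=p$, and we use a third pair of halvings,
\[
B=\{\alpha\le p\},\quad C=\{\alpha>p\}\cup\{b\},\qquad
B'=\{\beta<p\}\cup\{a\},\quad C'=\{\beta\ge p\}.
\]
This time $a,b,x\in U$ and $z,z'\in W$. By Lemma~\ref{lem_halvings}(b), the vertices $z$ and $z'$ lie on the same side of $abx$, which is again a contradiction.
\end{proof}

%=====================================================================
\section{Combinatorial description of crossing-minimal drawings}\label{sec_description}

We use three known facts.
\begin{enumerate}[(F1)]
\item The rotation system of a simple drawing of $K_n$ determines which pairs of edges cross. For $n\ge5$, two simple drawings are weakly isomorphic if and only if their rotation systems are equal or mutually inverse~\cite{Gioan,K11}.
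\item For $n\ge5$, an abstract rotation system of $K_n$ is realized by a simple drawing if and only if each of its restrictions to five vertices is~\cite{small,K20}.
\item Every chirotope on at most six elements is {\em realizable\/}: its elements can be represented by unit vectors in $\RR^3$ so that $\chi(a,b,c)=\sgn\det(a,b,c)$. This holds even for eight elements~\cite{GP}.
\end{enumerate}
If a chirotope $\chi$ is realized by generic unit vectors, then the spherical drawing on these vectors has the rotation system of $\chi$. Indeed, for the vectors $u_b$ at $a$ we can take the projections to the tangent plane at $a$.

\subsection{Small sides and balanced chirotopes}

Let $D$ be a simple drawing of $K_n$. Choosing a side of every triangle of $D$ is the same as choosing an alternating sign function $\chi$: we set $\chi(a,b,c)=+$ when the chosen side is on the left of the triangle traversed as $a,b,c$.

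\begin{lemma}\label{lem_sides}
The function $\chi$ is a balanced chirotope with the same rotation system as $D$ if and only if all the chosen sides are small.
\end{lemma}

\begin{proof}
Suppose that the chosen sides are small, and fix a vertex $a$. Place unit vectors $u_b$, $b\ne a$, at the corners of a regular $(n-1)$-gon, in the order of the rotation at $a$. If $\angle_a(b,c)<(n-1)/2$, then the right side of $abc$ is not small, so $\chi(a,b,c)=+=\sgn\det(u_b,u_c)$. By antisymmetry, the two signs also agree if $\angle_a(b,c)>(n-1)/2$. In the remaining case, $u_b$ and $u_c$ are opposite. The pairs of opposite vectors are disjoint, so we can turn one vector of each pair slightly to obtain the required sign. This changes neither the other signs nor the cyclic order. Thus $\chi$ is a chirotope with the rotation system of $D$. For fixed $a$ and $b$, there are as many vertices $c$ with $\angle_a(b,c)<(n-1)/2$ as with $\angle_a(b,c)>(n-1)/2$, and at most one with equality. Hence $\chi$ is balanced.

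Conversely, let $\chi$ be a balanced chirotope with the rotation system of $D$, and let $\chi(a,b,c)=+$. The counter-clockwise turn from $u_b$ to $u_c$ is less than $\pi$, so every vertex $d$ with $\angle_a(b,d)\le\angle_a(b,c)$ satisfies $\chi(a,b,d)=+$. Therefore
\[
\angle_a(b,c)\le\left\lceil\frac{n-2}2\right\rceil\le\frac{n-1}2 .
\]
Since $\chi(b,c,a)=\chi(c,a,b)=+$, the same bound holds for the other two angles of the left side.
\end{proof}

Both sides of a triangle are small only if all its angles equal $(n-1)/2$. So if every triangle of $D$ has a small side and $s$ triangles have two, then exactly $2^s$ balanced chirotopes have the rotation system of $D$. For even $n$ we always have $s=0$.

\subsection{Crossings of a balanced chirotope}

The next lemma is a form of the Dehn--Sommerville relations for neighborly oriented matroids; compare~\cite{SW,Sturmfels,Wagner}.

\begin{lemma}\label{lem_constant}
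If a simple drawing $D$ of $K_n$, $n\ge5$, has the rotation system of a balanced chirotope $\chi$, then $\crs(D)$ depends only on $n$.
\end{lemma}

\begin{proof}
Realize the restriction of $\chi$ to a $4$-element set by vectors. Their linear dependence is unique up to scaling and has no zero coefficient. We say that the set has {\em type\/} $i\in\{0,1,2\}$ if $i$ coefficients have one sign and $4-i$ have the other. The type depends only on $\chi$. Let $m_i$ be the number of sets of type $i$. The spherical drawing on four vectors has a crossing exactly when their type is $2$. By (F1),
\[
\crs(D)=m_2=\binom n4-m_1-m_0.
\]
It suffices to show that $m_1+4m_0$ and $m_0$ depend only on $n$.

For $a\in V$, consider the tournament on $V\setminus\{a\}$ with an arc from $b$ to $c$ whenever $\chi(a,b,c)=+$. A triple $b,c,d$ is cyclic exactly when $u_b,u_c,u_d$ are positively dependent, that is, when $b,c,d$ have equal signs in the dependence of $a,b,c,d$. So the $n$ tournaments contain $m_1+4m_0$ cyclic triples in total. A tournament on $n-1$ vertices with outdegrees $d_b$ has $\binom{n-1}3-\sum_b\binom{d_b}2$ cyclic triples. As $\chi$ is balanced, the outdegrees differ by at most one. Their sum is $\binom{n-1}2$, so their multiset is determined by $n$. Hence so is $m_1+4m_0$.

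To find $m_0$, we use the topological representation theorem~\cite[Chapter 5]{OM}. It represents $\chi$ by an arrangement of $n$ pseudocircles on the sphere, each with an open positive side $H_v$. Every vertex of the arrangement lies on exactly two pseudocircles $a,b$, and its position with respect to the others is given by the sign vector $\pm\chi(a,b,\cdot)$. For a nonempty set $A\subseteq V$, the intersection $H_A=\bigcap_{v\in A}H_v$ is empty or an open disc. It is nonempty if $|A|\le3$, and for $|A|=4$ it is empty exactly when $A$ has type $0$.

For a cell $F$ of the arrangement, of any dimension, let $j(F)$ be the number of elements $v$ with $F\subseteq H_v$. The sum of $(-1)^{\dim F}$ over the cells forming an open disc is $1$, and over all cells it is $2$. Summing over the sets $A$ of size $r$, we get
\begin{equation}\label{eq_euler}
\sum_F(-1)^{\dim F}\binom{j(F)}r=
\begin{cases}
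2&\text{if }r=0,\\
\binom nr&\text{if }r=1,2,3,\\
\binom n4-m_0&\text{if }r=4.
\end{cases}
\end{equation}
Let $h=\lfloor n/2\rfloor-1$. Since $\chi$ is balanced, $j$ equals $h$ or $h+1$ at every vertex of the arrangement. Each cell has a vertex in its closure, and the value of $j$ on the cell exceeds the value at this vertex by $0$, $1$ or $2$. Thus
\begin{equation}\label{eq_levels}
h\le j(F)\le h+3\qquad\text{for every cell }F,
\end{equation}
and so $\sum_F(-1)^{\dim F}\binom{j(F)-h}4=0$. As a polynomial in $j$, the difference $\binom{j-h}4-\binom j4$ is a linear combination of $\binom j0,\dots,\binom j3$ whose coefficients depend only on $h$. Hence~\eqref{eq_euler} determines $m_0$ in terms of $n$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm_main} and~\ref{thm_bijection}}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Theorem~\ref{thm_small} is the implication (i)$\Rightarrow$(ii), and Lemma~\ref{lem_sides} shows that (ii) and (iii) are equivalent. By Lemma~\ref{lem_constant}, all simple drawings of $K_n$ that satisfy (iii) have the same number of crossings. Hill's drawing satisfies (i), so it is one of them. The common number is therefore $Z(n)$, which proves (iii)$\Rightarrow$(i).
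\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bijection}]
Let $\chi$ be a balanced chirotope on $V$. By (F3), the restriction of its rotation system to any five elements is realized by a spherical drawing. By (F2), the whole rotation system is realized by a simple drawing. Theorem~\ref{thm_main} shows that this drawing is crossing-minimal and that every crossing-minimal drawing arises in this way.

For even $n$, no triangle has two small sides, so by Lemma~\ref{lem_sides} the rotation system determines $\chi$. Replacing $\chi$ by $-\chi$ inverts the rotation system. By (F1), the pairs $\{\chi,-\chi\}$ thus correspond bijectively to the weak isomorphism classes. By duality, they also correspond bijectively to the uniform neighborly oriented matroids of rank $n-3$ on $V$.
\end{proof}

%=====================================================================
\section{Convexity and subdrawings}\label{sec_convex}

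\subsection{Crossing-minimal drawings are pseudospherical}

Let $D$ be a crossing-minimal drawing of $K_n$, $n\ge5$. Choose a small side $\Delta_T$ of each triangle $T$, and let $\chi$ be the balanced chirotope given by Lemma~\ref{lem_sides}.

\begin{proof}[Proof of Corollary~\ref{cor_convex}]
We show that the sides $\Delta_T$ are convex and that $T'\subseteq\Delta_T$ implies $\Delta_{T'}\subseteq\Delta_T$. Each instance of these statements involves at most six vertices. We first check that it depends only on the restriction of $\chi$ to these vertices.

A simple drawing of $K_4$ has at most one crossing. So a vertex $v\notin T$ lies in $\Delta_T$ if and only if at least two of the three edges from the corners of $T$ to $v$ start into $\Delta_T$. This can be read from $\chi$ and its rotation system. An edge lies in $\Delta_T$ if and only if its ends do and it does not cross $T$, which is determined by (F1). Finally, let $T'\ne T$ be a triangle in $\Delta_T$, and let $v$ be a corner of $T$ that is not a corner of $T'$. The complement of $\Delta_T$, together with $v$, is a connected set disjoint from $T'$. Hence $\Delta_{T'}\subseteq\Delta_T$ if and only if $v\notin\Delta_{T'}$.

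By (F3), we may therefore verify each instance in a spherical drawing realizing the restriction of $\chi$. There $\Delta_T$ is the spherical convex hull of the corners of $T$, and both statements hold. Thus $D$ is h-convex, and it is pseudospherical by~\cite{ARS}.
\end{proof}

\subsection{Plane subdrawings}

Bergold {\it et al.}~\cite[Theorem 3.1]{Bergold} proved that in a convex drawing of $K_n$ all inclusion-maximal crossing-free subdrawings have the same number of edges. They also conjectured the following statement.

\begin{corollary}
In a crossing-minimal drawing of $K_n$, $n\ge3$, every inclusion-maximal crossing-free subdrawing is a triangulation of the sphere.
\end{corollary}

\begin{proof}
For $n\le4$ the drawing itself is a triangulation. Let $n\ge5$ and keep the notation above. By Corollary~\ref{cor_convex} and the quoted theorem, it suffices to find one crossing-free subdrawing with $3n-6$ edges.

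By~\eqref{eq_levels}, each cell of the arrangement of $\chi$ lies in at most $\lfloor n/2\rfloor+2<n$ positive sides. So the oriented matroid is not acyclic and has a positive circuit, that is, a set of type $0$. These four vertices induce a crossing-free $K_4$ whose faces are the sides $\Delta_T$ of its four triangles. We add the other vertices one at a time. A new vertex lies in some face $\Delta_T$. By convexity, its edges to the corners of $T$ lie in $\Delta_T$, and they divide it into three faces. By h-convexity, these faces are again the chosen sides of their triangles. The process ends with a triangulation on all $n$ vertices.
\end{proof}

\subsection{Complete subdrawings}

Theorem~\ref{thm_main} imposes a condition on every complete subdrawing of a crossing-minimal drawing. The doubling construction of Kortenkamp~\cite{Kortenkamp} shows that there is no further condition. We include a version of the construction for chirotopes.

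\begin{proposition}\label{prop_sub}
A rotation system of $K_r$, $r\ge3$, is induced by $r$ vertices of some crossing-minimal drawing of a complete graph if and only if it is the rotation system of a chirotope. In that case it occurs in a crossing-minimal drawing of $K_{2r}$.
\end{proposition}

\begin{proof}
Necessity follows from Theorem~\ref{thm_main}, since restrictions of chirotopes are chirotopes. (The crossing-free drawings of $K_3$ and $K_4$ have the rotation systems of spherical drawings.) For sufficiency, by Theorem~\ref{thm_bijection} it is enough to extend a chirotope $\chi$ on $r$ elements to a balanced chirotope on $2r$ elements.

Given distinct elements $a_1,a_2,a_3$ and a sign $\sigma$, the {\em lexicographic extension\/} $\sigma[a_1,a_2,a_3]$ adds an element $v$ with $\chi(x,y,v)=\sigma\chi(x,y,a_i)$, where $i$ is the least index with $a_i\notin\{x,y\}$. The result is a chirotope~\cite[Section 7.2]{OM}. Fix an element $o$ and add $o^*=+[o,c,d]$, for any two other elements $c,d$. Then, for each original element $a\ne o$ in turn, add $a^*=-[a,o,o^*]$. Put $(a^*)^*=a$ for every original $a$, and let $O=\{o,o^*\}$. We claim that the following identities hold for all $v\notin O$:
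\begin{align}
\chi(x,y,o^*)&=\chi(x,y,o)&&\text{if }x,y\notin O\text{ and }y\ne x^*,\label{eq_k1}\\
\chi(x,y,v^*)&=-\chi(x,y,v)&&\text{if }x,y\notin\{v,v^*\},\label{eq_k2}\\
\chi(v,y,v^*)&=-\chi(v,y,o)&&\text{if }y\notin\{v,v^*,o\},\label{eq_k3}\\
\chi(v,o,v^*)&=-\chi(v,o,o^*).\label{eq_k4}
\end{align}
For original $v$, each identity holds by definition when $o^*$ or $v^*$ is added. If an element $b^*$ added later occurs as $x$ or $y$, its defining rule replaces it by the same element on both sides, and the identity follows by induction. Identity~\eqref{eq_k2} is symmetric in $v$ and $v^*$. Together with alternation, it transfers~\eqref{eq_k3} and~\eqref{eq_k4} from $v$ to $v^*$. This proves the claim.

Now fix $x\ne y$ and consider the signs $\chi(x,y,\cdot)$. By~\eqref{eq_k2}, every pair $\{v,v^*\}\ne O$ that avoids $x$ and $y$ contributes one sign of each kind. If $\{x,y\}=O$, no other element remains. If exactly one of $x,y$ is in $O$, then $x^*$ and $y^*$ remain. If $y=x^*\notin O$, then $o$ and $o^*$ remain. In both cases the two signs are opposite, by~\eqref{eq_k3} and~\eqref{eq_k4}. In all other cases $o,o^*,x^*,y^*$ remain. The first two have the same sign by~\eqref{eq_k1}, and the last two have the other sign by~\eqref{eq_k3}. Thus the extension is balanced.
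\end{proof}

%=====================================================================
\section{Concluding remarks}

Our argument needs the exact equality $\crs(D)=Z(n)$. There are only $O(n^2)$ halvings, so their vectors alone cannot detect an excess of order $n^4$ in~\eqref{eq_dim}. We nevertheless expect that Theorem~\ref{thm_main} is stable.

\begin{conjecture}
For every $\varepsilon>0$ there is a $\delta>0$ such that, in every simple drawing of $K_n$ with at most $Z(n)+\delta n^4$ crossings, all but at most $\varepsilon n^3$ triangles have a side whose three angles are at most $(1/2+\varepsilon)n$.
\end{conjecture}

Balko, Fulek and Kyn\v{c}l~\cite{BFK} proposed a different strengthening of Hill's conjecture: every simple drawing of $K_n$ in the plane has at least $3\binom{k+4}4$ so-called ${\le}{\le}{\le}k$-edges for $0\le k<n/2-1$. We do not settle that conjecture. It depends on the choice of the outer face, which plays no role in the space $(\RR^X,\Omega)$.

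Zarankiewicz's conjecture on the crossing number of $K_{m,n}$ was also proved in 2026~\cite{OpenAI2}. It would be interesting to know whether an analogue of Lemma~\ref{lem_halvings} leads to a description of the crossing-minimal drawings of complete bipartite graphs.

\begin{thebibliography}{99}

\bibitem{small} B. M. \'Abrego, O. Aichholzer, S. Fern\'andez-Merchant, T. Hackl, J. Pammer, A. Pilz, P. Ramos, G. Salazar and B. Vogtenhuber, All good drawings of small complete graphs, {\em Proc. EuroCG 2015}, 57--60.

\bibitem{2page} B. M. \'Abrego, O. Aichholzer, S. Fern\'andez-Merchant, P. Ramos and G. Salazar, The 2-page crossing number of $K_n$, {\em Discrete Comput. Geom.} 49 (2013), 747--777.

\bibitem{shellable} B. M. \'Abrego, O. Aichholzer, S. Fern\'andez-Merchant, P. Ramos and G. Salazar, Shellable drawings and the cylindrical crossing number of $K_n$, {\em Discrete Comput. Geom.} 52 (2014), 743--753.

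\bibitem{AMRS} A. Arroyo, D. McQuillan, R. B. Richter and G. Salazar, Convex drawings of the complete graph: topology meets geometry, {\em Ars Math. Contemp.} 22 (2022); arXiv:1712.06380.

\bibitem{ARS} A. Arroyo, R. B. Richter and M. Sunohara, Extending drawings of complete graphs into arrangements of pseudocircles, {\em SIAM J. Discrete Math.} 35 (2021); arXiv:2001.06053.

\bibitem{Balko} M. Balko, Proof of the Harary--Hill conjecture: an exposition, arXiv:2610.34444 (2026).

\bibitem{BFK} M. Balko, R. Fulek and J. Kyn\v{c}l, Crossing numbers and combinatorial characterization of monotone drawings of $K_n$, {\em Discrete Comput. Geom.} 53 (2015), 107--143; arXiv:1312.3679.

\bibitem{Bergold} H. Bergold, S. Felsner, M. M. Reddy, J. Orthaber and M. Scheucher, Plane Hamiltonian cycles in convex drawings, arXiv:2403.12898 (2024).

\bibitem{OM} A. Bj\"orner, M. Las Vergnas, B. Sturmfels, N. White and G. M. Ziegler, {\em Oriented Matroids}, second edition, Cambridge University Press, 1999.

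\bibitem{BK} J. Bla\v{z}ek and M. Koman, A minimal problem concerning complete plane graphs, in: {\em Theory of Graphs and its Applications}, Czechoslovak Academy of Sciences, 1964, 113--117.

\bibitem{Gioan} E. Gioan, Complete graph drawings up to triangle mutations, {\em Discrete Comput. Geom.} 67 (2022), 985--1022.

\bibitem{GP} J. E. Goodman and R. Pollack, Proof of Gr\"unbaum's conjecture on the stretchability of certain arrangements of pseudolines, {\em J. Combin. Theory Ser. A} 29 (1980), 385--390.

\bibitem{Guy60} R. K. Guy, A combinatorial problem, {\em Nabla (Bull. Malayan Math. Soc.)} 7 (1960), 68--72.

\bibitem{HH63} F. Harary and A. Hill, On the number of crossings in a complete graph, {\em Proc. Edinburgh Math. Soc.} 13 (1963), 333--338.

\bibitem{Kortenkamp} U. H. Kortenkamp, Every simplicial polytope with at most $d+4$ vertices is a quotient of a neighborly polytope, {\em Discrete Comput. Geom.} 18 (1997), 455--462.

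\bibitem{K11} J. Kyn\v{c}l, Simple realizability of complete abstract topological graphs in P, {\em Discrete Comput. Geom.} 45 (2011), 383--399.

\bibitem{K20} J. Kyn\v{c}l, Simple realizability of complete abstract topological graphs simplified, {\em Discrete Comput. Geom.} 64 (2020), 1--27.

\bibitem{KMO} J. Kyn\v{c}l, MathOverflow question (2013) and answer (2026) on drawings of $K_n$ with $Z(n)$ crossings, as reported in~\cite[Section 1.3]{Salazar}.

\bibitem{Mohar} B. Mohar, On a conjecture by Anthony Hill, arXiv:2009.03418 (2020).

\bibitem{OpenAI} OpenAI, The crossing number of complete graphs, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{OpenAI2} OpenAI, The crossing number of complete bipartite graphs, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Padrol} A. Padrol, Many neighborly polytopes and oriented matroids, {\em Discrete Comput. Geom.} 50 (2013), 865--902.

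\bibitem{Salazar} G. Salazar, The proof of the Harary--Hill conjecture: a detailed exposition and an extension to rotation systems, arXiv:2611.03515 (2026).

\bibitem{SW} E. Streltsova and U. Wagner, Sublevels in arrangements and the spherical arc crossing number of complete graphs, arXiv:2504.07770 (2025).

\bibitem{Sturmfels} B. Sturmfels, Neighborly polytopes and oriented matroids, {\em European J. Combin.} 9 (1988), 537--546.

\bibitem{Tutte} W. T. Tutte, Toward a theory of crossing numbers, {\em J. Combin. Theory} 8 (1970), 45--53.

\bibitem{Wagner} U. Wagner, On a geometric generalization of the Upper Bound Theorem, {\em Proc. FOCS 2006}, 635--645.

\end{thebibliography}

\end{document}
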